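\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Prob}{P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\br}{br}
\newcommand{\B}{\mathbf{B}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Belief propagation and replica symmetry breaking for minimum weight factors of the random complete graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of the complete graph independent exponential weights, and ask for the lightest subgraph in which the degree of each vertex lies in a prescribed set. If no set skips two integers in a row, we show that the scaled minimum converges to the area of an explicit plane region, that the optimum is essentially unique, and that belief propagation finds it. These are the degree sets for which the problem is known to be solvable in polynomial time. If some set does skip two integers in a row, and no set contains two consecutive integers, we prove that replica symmetry is broken. In units where the optimum is of order $n$, there are then solutions of bounded excess cost that differ from it in order $n$ edges, and no local algorithm finds the optimum.
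\end{abstract}

\section{Introduction}
Let each vertex $v$ of a graph carry a set $B_v$ of nonnegative integers. A \emph{factor} is a set $F$ of edges with $\deg_F(v)\in B_v$ for all $v$ \cite{Lov}. Given edge weights $\xi_e$, its cost is $\xi(F)=\sum_{e\in F}\xi_e$. Matchings, edge covers and many-to-one matchings are all factors.

A set has a \emph{long gap} if two successive elements of it differ by at least $3$. Without long gaps, a minimum cost factor can be found in polynomial time \cite{Cor,DP,Kob}. If all $B_v$ equal a fixed finite set that has a long gap and excludes $0$, the problem is NP-hard; see \cite{MSS}.

With independent random weights on a complete or complete bipartite graph, several factor problems have been solved one at a time \cite{Ald,Was10,HW,KS,Kha}. In each case the answer is the one given by the replica symmetric cavity method. Khandwawala \cite{Kha} notes how few problems the rigorous form of this method has reached. We ask here how far it can reach. We find that its limit is set by the same long gaps that govern worst-case complexity.

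\section{Examples of factor problems}
\subsection{Parity constraints}
Require odd degree on a set $T$ of terminals and even degree elsewhere. A minimum factor is a minimum $T$-join: the cheapest way to pair the terminals by paths. It is the main step in the Chinese postman problem. There are no long gaps here, but the cavity recursion is not monotone, as it is for matchings and covers.

\subsection{Locked constraints}
Following \cite{ZM}, call a set \emph{locked} if it contains no two consecutive integers. The sets $\{1\}$, $\{2\}$, $\{1,3\}$ and $\{1,4\}$ are locked. Under such constraints a change of one edge always forces a change at both of its ends. We shall see that $\{1,3\}$ behaves like perfect matching, while $\{1,4\}$ behaves like a spin glass.

\section{Background and overview of the methods}
M\'ezard and Parisi \cite{MP} predicted the $\zeta(2)$ limit for random matching. Aldous \cite{Ald} proved it by the \emph{objective method} \cite{AS}, which solves the problem on the limiting infinite tree through a recursive distributional equation (RDE) \cite{AB}. He also proved \emph{asymptotic essential uniqueness}: every nearly optimal matching is close to the optimal one. He proposed this property as a mathematical counterpart of replica symmetry.

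Salez and Shah \cite{SS} showed that belief propagation (BP) finds the optimal matching. The same was shown for edge covers in \cite{KS} and for many-to-one matchings in \cite{Kha}. W\"astlund \cite{Was10} expressed the limits for prescribed degrees and for the travelling salesman problem as areas, and Hessler and W\"astlund \cite{HW} extended that approach to edge covers. Our solution of the RDE by a first integral follows \cite{PW}. For related work on sparse graphs, see \cite{Sal,ELMP}.

On the other side, Martin, M\'ezard and Rivoire \cite{MMR} predicted replica symmetry breaking for hypergraph matching. Zdeborov\'a and M\'ezard \cite{ZM} studied the large rearrangements that locked constraints force. System-size excitations of bounded cost are the usual zero-temperature signature of replica symmetry breaking \cite{KM}. Rigorous results in this direction include multiple valleys at excess cost $o(n)$ in Gaussian models \cite{Cha}, and one-step symmetry breaking in regular NAE-SAT with long clauses \cite{NSS}.

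\section{Contributions of this paper}
We solve the RDE for all degree sets without long gaps at once. We prove optimality by splitting the weight of each edge between its ends. This certificate is in the spirit of \cite{Ald} and of convex max-product algorithms \cite{WYM}. Its case of equality gives uniqueness and the convergence of BP, with no use of monotonicity.

Our main new tool concerns long gaps. We count, in two ways, the points of weight space at which the optimum changes. The count shows that a positive proportion of the vertices in a typical change are branch points. Small subgraphs of a sparse random graph have few branch points, so the change must be macroscopic. This argument uses neither a cavity solution nor a large parameter.

We do not compute the limit in the presence of long gaps. Nor do we classify individual sets that have a long gap but are not locked. We work on the complete graph, so the bipartite result of \cite{Kha} is not literally a special case.

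\section{Main results}
Fix a finite family $\mathcal B$ of nonempty sets of nonnegative integers. The sets may be infinite. We assume that none equals $\{0\}$ and that at least one excludes $0$. Let $\B$ be a random element of $\mathcal B$ taking each value with positive probability.

The vertices of $K_n$ carry deterministic sets $B_v\in\mathcal B$ whose empirical law converges to that of $\B$. We consider only those $n$ for which one can choose $d_v\in B_v$ with even sum. The weights $\xi_e$ are independent exponentials with mean $n$. Write $F_n^*$ for the optimal factor, $M_n$ for its cost, and $G_L$ for the graph of edges of weight at most $L$.

Let $(N_t)$ be a Poisson counting process of rate $1$, independent of $\B$. For $0\le a\le b$ define
\[
\Psi(a,b)=\E\dist\bigl([N_a,N_b],\B\bigr).
\]

\begin{theorem}\label{thm:limit}
If no set in $\mathcal B$ has a long gap, then $M_n/n$ converges in $L^1$ to
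\[
c_*=\operatorname{area}\{(a,b):0\le a\le b,\ \Psi(a,b)>a\}.
\]
\end{theorem}

For $\B=\{1\}$ the region is given by $e^{-a}+e^{-b}>1$, and $c_*=\pi^2/12$. For $\B=\{2\}$ we recover the travelling salesman constant $2.0415\ldots$ of \cite{Was10}. For edge covers the region is given by $a<e^{-b}$. For $T$-joins with $|T|\sim\pi n$, $0<\pi\le1$, it is given by
\[
ae^b<\pi\cosh a+(1-\pi)\sinh a .
\]

To define BP, let $\eta=(\eta_i)$ be a real sequence tending to $+\infty$, and put
\[
C_B(\eta)=\min\Bigl\{\sum_{i\in I}\eta_i:|I|\in B\Bigr\},\qquad g_B(\eta)=C_B(\eta)-C_{B-1}(\eta),
\]
where $B-1=\{j\ge0:j+1\in B\}$. Let $[x]_K$ be the point of $[-K,K]$ nearest to $x$. Let $\mu$ be the explicit law in Lemma~\ref{lem:rde} below.
\begin{description}
\item[Initialization:] the messages $X^0(u\to v)$ are independent copies of $[X]_K$, with $X\sim\mu$.
\item[Update rule:] $X^{k+1}(v\to u)=\bigl[g_{B_v}\bigl(\xi_{vw}-X^k(w\to v):w\sim v,\ w\ne u\bigr)\bigr]_K$. A finite list is padded with $K,K+1,\dots$.
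\item[Decision rule:] $F^{k,K}=\{uv:\xi_{uv}<X^k(u\to v)+X^k(v\to u)\}$.
\end{description}

A \emph{local rule} selects edges of $G_L$. It decides on each edge from its neighbourhood of radius $r$ in $G_L$, including the weights, the degree sets and auxiliary i.i.d.\ marks. Here $r$, $L$ and the decision function do not depend on $n$. We call the optimum \emph{local} if for every $\eps>0$ some local rule has an output $F$ with $\limsup_n\Prob(|F\sd F_n^*|>\eps n)\le\eps$.

\begin{theorem}\label{thm:bp}
Suppose that no set in $\mathcal B$ has a long gap.
\begin{enumerate}
\item[(a)] If $\eps_n\to0$, then $n^{-1}\max\{|F\sd F_n^*|:F\text{ a factor},\ \xi(F)\le M_n+\eps_nn\}\to0$ in probability.
\item[(b)] The optimum is local, and the rule can be taken to be $F^{k,K}$ for suitable $k$ and $K$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:rsb}
Suppose that all sets in $\mathcal B$ are locked and that at least one has a long gap.
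\begin{enumerate}
\item[(a)] For every $\eps>0$ there are $\delta>0$ and $K<\infty$ such that, for large $n$,
\[
\Prob\bigl(\text{some factor $F$ has }\xi(F)\le M_n+K\text{ and }|F\sd F_n^*|\ge\delta n\bigr)\ge1-\eps.
\]
\item[(b)] For some $\delta>0$ and all large $n$, the optimum has on average at least $\delta n$ edges with this property: deleting that one edge from $K_n$ changes the optimum in more than $\delta n$ edges.
\item[(c)] The optimum is not local.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $B$ be locked, with $0\notin B$. For $\B=B$, asymptotic essential uniqueness and locality each hold if and only if $B$ has no long gap. Likewise, consider any collection of sets closed under nonempty intersections with intervals. Each property holds for all models drawn from the collection if and only if no member has a long gap.
\end{corollary}
\begin{proof}
Combine Theorems~\ref{thm:bp} and~\ref{thm:rsb}. In the second statement, for a long gap between $\alpha<\beta$, use $\mathcal B=\{\{\alpha,\beta\},\{\beta\}\}$.
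\end{proof}

\section{Local weak convergence}
In the \emph{Poisson weighted infinite tree} (PWIT), with root $\phi$, the weights from each vertex to its children form independent Poisson processes of rate $1$. We label the vertices by independent copies of $\B$. We use the following standard facts \cite{Ald,AS,AL}.

For fixed $L$ and $r$, the radius $r$ neighbourhoods in $G_L$ of finitely many uniform vertices converge in total variation to independent copies of the corresponding neighbourhood in the PWIT. Averages of uniformly integrable local statistics therefore obey a law of large numbers.

A random decoration of the PWIT is \emph{involution invariant}, or just \emph{invariant}, if
\[
\E\sum_{v\sim\phi}f(\phi,v)=\E\sum_{v\sim\phi}f(v,\phi)
\]
for every nonnegative function $f$ of the decorated tree and a directed edge. The left side defines the \emph{edge-rooted measure}. Under it, the tree is a pair of independent PWITs joined by an edge whose weight has Lebesgue measure on $(0,\infty)$.

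Any random edge sets in $K_n$ have subsequential local limits, and these are invariant. Invariance implies the mass transport principle, which is the same identity with sums over all vertices. In particular, what holds almost surely at the root holds almost surely everywhere. Two invariant decorations, taken conditionally independent given the labelled tree, are jointly invariant. Indeed, both conditional laws commute with reversal of the root edge.

We also need a crude bound. Throughout, $C$ denotes constants independent of $n$.

\begin{lemma}\label{lem:crude}
Suppose that the $B_v$ belong to a fixed finite family, that they admit a choice with even sum, and that at least a fixed positive fraction exclude $0$. Then $\E M_n\le Cn$ for large $n$.
\end{lemma}
\begin{proof}
Choose bounded $d_v\in B_v$ with even sum. For large $n$ the Erd\H{o}s--Gallai theorem gives a graph with these degrees. Colour it with boundedly many colours, so that vertices within distance two have different colours. The edges between two colour classes form a matching. Replace each such matching by the cheapest perfect matching between the same two sets of endpoints. The result is a factor. A matching of size $m$ contributes $n\sum_{i\le m}i^{-2}<2n$ in expectation \cite{LW,NPS}.
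\end{proof}

Until Section~\ref{sec:rsb}, no set has a long gap.

\section{Recursive distributional equation}
The cavity method leads to the equation
\begin{equation}\label{eq:rde}
X\overset{D}{=}g_{\B}(\xi_i-X_i:i\ge1).
\end{equation}
Here $(\xi_i)$ is a Poisson process of rate $1$, the $X_i$ are copies of $X$, and everything on the right is independent.

For a set $B$ write $\ell=\min B$ and $h=\sup B$. Call an integer of $(\ell,h)\setminus B$ a \emph{hole}. Both neighbours of a hole lie in $B$. Let $\eta_{(1)}\le\eta_{(2)}\le\cdots$ be the entries of $\eta$, and let $j$ of them be negative. The partial sums are convex in their length and least at length $j$. Comparing the allowed lengths nearest to $j$ gives
\[
g_B(\eta)=\begin{cases}
\eta_{(\ell)}&\text{if }j<\ell,\\
\eta_{(h)}&\text{if }j\ge h,\\
\min_i|\eta_i|&\text{if $j$ is a hole},\\
-\min_i|\eta_i|&\text{if $j+1$ is a hole},\\
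0&\text{otherwise.}
\end{cases}
\]
Let $N(y)$ count the entries below $y$. If $x\ge0$ and $\pm x$ are not entries, it follows that
\begin{equation}\label{eq:count}
\begin{aligned}
g_B(\eta)>x&\iff N(x)<\ell,\text{ or }N(-x)=N(x)\text{ is a hole};\\
g_B(\eta)<-x&\iff N(-x)\ge h,\text{ or }N(-x)=N(x)\text{ is one less than a hole}.
\end{aligned}
\end{equation}
In particular $[g_B]_K$ depends only on the entries below $K$. So BP is a local rule on $G_{2K}$.

\subsection{Solution to the RDE}
Since holes are isolated,
\[
\Psi(a,b)=\E(\ell-N_b)^++\E(N_a-h)^++e^{-b}\E\sum_{i\text{ a hole}}\frac{a^i}{i!}.
\]
Put $p=-\partial_b\Psi$ and $q=\partial_a\Psi$. Differentiation shows that $p$ and $q$ are the probabilities of the two disjoint events in \eqref{eq:count} when $(N(-x),N(x))=(N_a,N_b)$. Hence $1-q\ge p>0$.

The function $H=\Psi-a$ is therefore strictly decreasing in each variable. Also
\begin{equation}\label{eq:H}
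H(a,b)=\E(\ell-N_b)^++\Prob(N_a=N_b\text{ is a hole})-\E\min(N_a,h).
\end{equation}
Thus $H(0,b)>0$. We have $H(t,t)<0$ for large $t$, since $h\ge1$ always and $h\ge2$ when there is a hole. Let $a_0$ solve $H(a_0,a_0)=0$, and solve
\begin{equation}\label{eq:ode}
a'=-p(a,b),\qquad b'=1-q(a,b),\qquad a(0)=b(0)=a_0.
\end{equation}

\begin{lemma}\label{lem:rde}
There is a law $\mu$ with $\Prob(X>x)=-a'(x)$ and $\Prob(X<-x)=1-b'(x)$ for $x\ge0$. It has exponential tails and solves \eqref{eq:rde}.
\end{lemma}
\begin{proof}
Along \eqref{eq:ode} the derivative of $H$ is $(q-1)(-p)-p(1-q)=0$. So $H=0$, and the solution stays in $0<a\le b$ for all $x\ge0$. If $b$ were bounded, then $p$ would be bounded below and $a$ would reach zero. Hence $b\to\infty$. Now \eqref{eq:H} gives $1-e^{-a}\le Ce^{-b/2}$. Thus $a$, $p$ and $q$ are $O(e^{-b/2})$, and $b'\to1$.

Define a continuous, strictly increasing function by $\Lambda(-x)=a(x)$ and $\Lambda(x)=b(x)$ for $x\ge0$. Let $\eta$ be a Poisson process with $\E N(y)=\Lambda(y)$, and set $X=g_\B(\eta)$. By \eqref{eq:count}, $X$ has the stated tails. Integrating them gives $\E(X+y)^+=\Lambda(y)$ for all real $y$. But $\E(X+y)^+$ is the mean number of points of the Poisson process $(\xi_i-X_i)$ below $y$. So this process has the law of $\eta$.
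\end{proof}

\section{Optimal involution invariant factor on the infinite tree}
By Lemma~\ref{lem:rde} and Kolmogorov's extension theorem, the PWIT carries messages towards the root that satisfy
\[
X(v\to u)=g_{B_v}\bigl(\xi_{vw}-X(w\to v):w\sim v,\ w\ne u\bigr).
\]
Those sent from any one level are i.i.d.\ with law $\mu$, independent of the weights and labels nearer the root. The same recursion then defines the messages away from the root. Under the edge-rooted measure the two sides, with their inward messages, are independent and identically distributed. So the process is invariant.

For $e=uv$ define the \emph{input} at $v$ and the \emph{signed margin} by
\[
\eta_{v,e}=\xi_e-X(u\to v),\qquad\sigma_e=\xi_e-X(u\to v)-X(v\to u).
\]
The inputs at the root form a Poisson process with continuous mean function $\Lambda$. So at every vertex, distinct finite sets of inputs have distinct sums.

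Call a set of edges at $v$ \emph{allowed} if its size is in $B_v$. Let $S(v)$ be the allowed set of least total input. The least total with $e$, minus the least total without $e$, is $\eta_{v,e}-X(v\to u)=\sigma_e$. Thus $e\in S(v)$ exactly when $\sigma_e<0$. This condition is symmetric, so $S=\{e:\sigma_e<0\}$ is an invariant factor. The \emph{margin} $m_e=|\sigma_e|>0$ is the least excess of an allowed set that disagrees with $S(v)$ at $e$.

\subsection{Evaluating the cost}
For an invariant edge set $T$, let $T(v)$ be its set of edges at $v$, and put $\cost(T)=\frac12\E\sum_{e\in T(\phi)}\xi_e$.

\begin{lemma}
We have $\cost(S)=c_*$.
\end{lemma}
\begin{proof}
Let $X,X'$ be independent with law $\mu$. Since $\Lambda(-y)=\E(X-y)^+$ and $\Lambda'(y)=\Prob(X'>-y)$ almost everywhere,
\[
\cost(S)=\frac12\int_0^\infty z\Prob(X+X'>z)\,dz
=\frac12\int_{\mathbb R}\Lambda(-y)\Lambda'(y)\,dy
=\frac12\int_0^\infty(ab'-ba')\,dx.
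\]
This is the area swept by the segment from the origin to $(a(x),b(x))$. The swept region is $\{0\le a\le b,\ H\ge0\}$, up to its boundary.
\end{proof}

\subsection{Optimality in the class of involution invariant factors}
Split the weight of $e=uv$ as $\xi_e=\theta_{u,e}+\theta_{v,e}$, where
\[
\theta_{v,e}=\eta_{v,e}-\tfrac12\sigma_e=\tfrac12\bigl(\xi_e+X(v\to u)-X(u\to v)\bigr).
\]
If $T$ has finite cost and is jointly invariant with the messages, then
\begin{equation}\label{eq:split}
\E\sum_{e\in T(\phi)}\theta_{\phi,e}=\cost(T).
\end{equation}
To justify the use of invariance, bound either message $X_e$ on $e$ by $|X_e|\le\xi_e+|X_e|\ind\{|X_e|>\xi_e\}$. The last term, summed over all edges at $\phi$, has mean $\E X^2<\infty$.

Fix $v$. Put $\chi_e=-\eta_{v,e}$ for $e\in S(v)$, and $\chi_e=\eta_{v,e}$ for the other edges at $v$. A \emph{move} is a set $I$ of one or two edges such that $S(v)\sd I$ is allowed. Every edge $e$ in a move $I$ satisfies $m_e\le\sum_{f\in I}\chi_f$. Call $e$ and $f$ \emph{partners at $v$} if $\{e,f\}$ is a two-edge move and $m_e=m_f=\chi_e+\chi_f$.

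\begin{lemma}\label{lem:dual}
Every allowed set $A$ at $v$ satisfies $\sum_{e\in A}\theta_{v,e}\ge\sum_{e\in S(v)}\theta_{v,e}$. If equality holds, every edge of $A\sd S(v)$ has a partner at $v$ in $A\sd S(v)$.
\end{lemma}
\begin{proof}
The difference of the two sides is the sum of $\chi_e-m_e/2$ over $A\sd S(v)$. We cover this set by weighted moves, giving each edge total weight one.

First pair edges of $A\setminus S(v)$ with edges of $S(v)\setminus A$. The $j$ edges left over are all of one kind. If each of them alone is a move, use these moves. Otherwise $j\ge2$, and every pair of them is a move because $B_v$ has no long gap. Then use every such pair with weight $1/(j-1)$.

A one-edge move contributes at least $m_e/2>0$. A two-edge move contributes $\chi_e+\chi_f-(m_e+m_f)/2\ge0$, with equality only for partners.
\end{proof}

By \eqref{eq:split} and Lemma~\ref{lem:dual}, every invariant factor has cost at least $c_*$.

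\section{Endogeny}
We now show that $S$ depends on the weights and labels alone. The numbers $\chi_f$ at a vertex are distinct, so an edge has at most one partner at each end. Partnership therefore divides the edges into paths, which we call \emph{chains}. The margin is constant along a chain.

\begin{lemma}\label{lem:chain}
Almost surely all chains are finite.
\end{lemma}
\begin{proof}
\emph{Chains with one endpoint.} Let each vertex of such a chain, of margin at most $R$, send unit mass to the endpoint. The mean number of edges at $\phi$ with margin at most $R$ is at most $2R$. So the mean outflow is finite, while an endpoint receives infinite mass. By mass transport there are no such chains.

\emph{Doubly infinite chains within $S$.} Let $Z$ be their union. Partners $e,f\in S(v)$ satisfy $\theta_{v,e}+\theta_{v,f}=0$. Hence $\cost(Z)=0$ by \eqref{eq:split}, and $Z$ is empty.

\emph{The remaining case.} Suppose that, with positive edge-rooted measure, the root edge $e=uv$ is not in $S$ and its chain is infinite on the side of $u$. This event is determined by the pair $(Y,y)$, where $Y$ is the side of $u$ with its inward messages and $y=\eta_{u,e}$. So it corresponds to a set of pairs of positive measure for $\Prob\otimes\mathrm{Lebesgue}$. Each such pair has $\sigma_e=y-X(u\to v)>0$.

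Fix such a pair. With positive probability, the side of $v$ has $\ell=\min B_v\ge1$ and inputs at $v$, other than that of $e$, satisfying
\[
\max(0,-y)<\eta_{(\ell)}<\eta_{(\ell+1)}<\eta_{(\ell)}+\sigma_e.
\]
Then $X(v\to u)=\eta_{(\ell)}$, and the weight $\xi_e=y+\eta_{(\ell)}$ that produces $y$ is positive. By Fubini's theorem these configurations have positive edge-rooted measure.

In them, $\eta_{v,e}=\eta_{(\ell)}+\sigma_e$ and $S(v)$ consists of the first $\ell$ edges. A partner $f$ of $e$ at $v$ must have $\chi_f=m_e-\chi_e=-\eta_{(\ell)}$, so it must be the $\ell$th edge. But that edge has margin at most $\eta_{(\ell+1)}-\eta_{(\ell)}<m_e$. So the chain of $e$ has exactly one endpoint, which we have excluded.
\end{proof}

\begin{theorem}\label{thm:unique}
The factor $S$ is a measurable function of the labelled PWIT. It is the only invariant factor of cost at most $c_*$.
\end{theorem}
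\begin{proof}
Let $T$ be such a factor, conditionally independent of the messages given the tree. By \eqref{eq:split}, equality holds in Lemma~\ref{lem:dual} at every vertex. So each edge of $T\sd S$ has a partner in $T\sd S$ at both ends. Lemma~\ref{lem:chain} gives $T=S$. Taking for $T$ a conditionally independent copy of $S$ proves measurability.
\end{proof}

\section{Belief propagation}
\subsection{Convergence of BP on the PWIT}
\begin{lemma}\label{lem:bp}
On the PWIT,
\[
\lim_{k\to\infty}\limsup_{K\to\infty}\E\sum_{e\ni\phi}(1+\xi_e)\ind\{e\in F^{k,K}\sd S\}=0.
\]
\end{lemma}
\begin{proof}
First take $K=\infty$, and fix the weight $z$ of the root edge $e$. Let $\mathcal G_k$ be generated by the weights and labels that $k$ iterations read. Put $s=\ind\{e\in S\}$ and $s_k=\ind\{e\in F^{k,\infty}\}$. By construction, $s$ and $s_k$ have the same conditional law given $\mathcal G_k$. Hence
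\[
\E|s_k-s|\le2\E\bigl|s-\E(s\mid\mathcal G_k)\bigr|.
\]
This tends to zero for almost every $z$, by Theorem~\ref{thm:unique}. It is dominated by a constant times $\Prob(X+X'>z)$, so we may integrate against $(1+z)\,dz$.

It remains to show, for fixed $k$, that the clipped messages $X^{k,K}$ converge in probability to the unclipped ones, with exponential upper tails uniformly in large $K$. This is clear for $k=0$. Assume it for $k$.

The next inputs form a Poisson process with mean function $\E(X^{k,K}+y)^+$. By tightness, their mean number in $[-x,x]$ is at least $(x-C)/2$. So \eqref{eq:count} gives the tail bound for $k+1$. The mean number of inputs below $y$ that come from edges heavier than $R$ is $\E(X^{k,K}+y-R)^+$. This is uniformly small for large $R$. When there are none, $[g_B]_y$ is a continuous function of the finitely many other inputs. Convergence for $k+1$ follows.
\end{proof}

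\subsection{Completing the upper bound}
We repair the output of BP with a few fresh edges, as in \cite{Fri,Was12}.

\begin{lemma}\label{lem:patch}
Fix $\gamma>0$ and a small $\eps>0$. Consider a bipartite graph with $N\in[\gamma n,n]$ vertices on each side, degrees at least $0.99N$, and independent exponential weights of mean $n$. Add a fixed matching of zero weight that misses at most $\eps n$ vertices on each side. With probability $1-o(1)$ there is a perfect matching of weight at most $C_\gamma n\sqrt{\eps\log(1/\eps)}$.
\end{lemma}
\begin{proof}
Let each vertex $v$ select its $20$ cheapest random edges, and let $Y_v$ be the largest of their weights. Selections on one side are independent. The probability that some $j\le N/2$ vertices on one side select fewer than $1.2j$ neighbours is at most
\[
2\sum_{1\le j\le N/2}\Bigl[\frac{eN}{j}\Bigl(\frac{eN}{1.2j}\Bigr)^{1.2}\Bigl(\frac{1.22j}{N}\Bigr)^{20}\Bigr]^j=o(1).
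\]
Also $\sum_vY_v^2\le C_\gamma n$ with probability $1-o(1)$.

Suppose a matching misses $j$ vertices on each side. Grow alternating paths from both sides along selected edges. Until an augmenting path is found, each reached set grows by a factor $1.2$ per step up to size $N/2$. Sets larger than $N/2$ on the same side meet. So there is an augmenting path of length $O(1+\log(N/j))$. Summing over $j\le\eps n$, we obtain a perfect matching with $O(n\eps\log(1/\eps))$ selected edges. Charge each to a vertex that selected it, and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\E(M_n/n-c_*)^+\to0$.
\end{lemma}
\begin{proof}
Let $r\ge1$ be an integer bounding the least even and the least odd element, where they exist, of each set in $\mathcal B$. For $0<\lambda<1$, realize the weights as
\[
\xi=\min\Bigl(\frac{\xi^0}{1-\lambda},\frac{(r+1)\xi^1}{\lambda},\dots,\frac{(r+1)\xi^{r+1}}{\lambda}\Bigr),
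\]
where the $\xi^i$ are independent copies of $\xi$. Run BP on $\xi^0$, with $k,K$ making the expectation in Lemma~\ref{lem:bp} less than $\eps$. By the law of large numbers, with probability $1-o(1)$ its output $F$ satisfies
\[
\xi^0(F)\le(c_*+\eps)n,\qquad\sum_v\dist(\deg_F(v),B_v)\le\eps n,
\]
and it has maximum degree $o(n)$.

Moreover $F$ contains a matching of size $\gamma n$, with $\gamma>0$ independent of small $\eps$. Indeed, $|F|/n$ is bounded below, and a maximal matching $J\subset F$ satisfies $|F|\le2\Delta|J|+\sum_v(\deg_F(v)-\Delta)^+$. With probability $1-o(1)$ the last sum is at most $(\E(\deg_S(\phi)-\Delta)^++\eps)n$. Now fix $\Delta$ large.

Delete at most $\eps n$ edges so that no degree exceeds $\sup B_v$. If some set contains both parities, also delete all edges at one vertex $v_0$ with such a set. Give each vertex as its target the least allowed degree not below its present one. At $v_0$, use instead the least even or least odd element, so as to make the sum of the targets even. If there is no $v_0$, this sum is even by assumption. At most $4\eps n$ vertices are now below target, each by at most $r$.

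Group the missing units of degree into ordered pairs, each with a \emph{source} and a \emph{sink}. By K\"onig's edge colouring theorem, the pairs split into $r$ rounds, in each of which a vertex is at most once a source and at most once a sink. Give each round its own $\lfloor\gamma n/2r\rfloor$ surviving edges of $J$ that avoid the deficient vertices. Orient these edges arbitrarily.

In round $i$, put sources and tails on the left, and sinks and heads on the right. Allow all left--right pairs except source--sink pairs and edges already present. The allowed pairs are distinct edges of $K_n$. For small $\eps$, Lemma~\ref{lem:patch} applies with the weights $\xi^i$. Replacing the oriented edges by the resulting perfect matching supplies exactly the missing units of this round.

Thus $M_n/n\le(c_*+\eps)/(1-\lambda)+C\lambda^{-1}\sqrt{\eps\log(1/\eps)}$, except on an event of probability $o(1)$ that is independent of $\xi^{r+1}$. On that event use the optimum for $\xi^{r+1}$ and Lemma~\ref{lem:crude}. Let $\eps\to0$, and then $\lambda\to0$.
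\end{proof}

\subsection{Completing the proofs of Theorems~\ref{thm:limit} and~\ref{thm:bp}}
Let $F_n$ be factors with $(\xi(F_n)/n-c_*)^+\to0$ in probability. With probability $1-o(1)$, at most $(c_*+1)n/L$ of their edges are heavier than $L$. Every subsequential local limit of $F_n$ is therefore a factor. It is invariant and has cost at most $c_*$. By Theorem~\ref{thm:unique} it is $S$.

By Lemma~\ref{lem:upper} this applies to $F_n^*$. Counting only edges of $G_L$ and letting $L\to\infty$ gives $\liminf\E M_n/n\ge c_*$. With Lemma~\ref{lem:upper}, this proves Theorem~\ref{thm:limit}.

The output of BP is a fixed function of a neighbourhood whose law converges in total variation. So $(F_n,F^{k,K})$ converges locally to $(S,F^{k,K})$. By Lemma~\ref{lem:bp}, for each $\eps>0$ there are $k,K$, independent of the sequence $F_n$, with
\[
\limsup_n\Prob(|F_n\sd F^{k,K}|>\eps n)\le\eps.
\]
Taking $F_n=F_n^*$ gives Theorem~\ref{thm:bp}(b). Taking also a factor that attains the maximum in (a) gives (a).\qed

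\section{Replica symmetry breaking}\label{sec:rsb}
We now assume the hypotheses of Theorem~\ref{thm:rsb}. Fix $B^*\in\mathcal B$ with successive elements $\alpha$ and $\beta\ge\alpha+3$, and fix $B^\circ\in\mathcal B$ with $0\notin B^\circ$. Let $V^*$ and $V^\circ$ be the corresponding sets of vertices. In a given factor, a vertex of $V^*$ is \emph{high} if its degree is at least $\beta$, and \emph{low} otherwise. Symmetry will refer to permutations of vertices that preserve the degree sets.

\subsection{Walls}
For an edge $e$, let $D_e$ be the symmetric difference of the best factor containing $e$ and the best factor avoiding it. Let $\tau_e$ be the threshold such that $e\in F_n^*$ exactly when $\xi_e<\tau_e$. These are the analogues of the critical droplet and critical value of \cite{NS}. Both are independent of $\xi_e$. For fixed $R$ and large $n$ we have $\E[\xi_e;\xi_e\le R]\ge R^2/3n$. So Lemma~\ref{lem:crude} gives
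\begin{equation}\label{eq:tau}
\sum_e\Prob(\tau_e>R)\le Cn^2/R^2.
\end{equation}

A \emph{wall point} is a positive weight vector at which exactly two factors $F,F'$ are optimal. There we write $D=F\sd F'$. Such points lie in a hyperplane with normal $\ind_F-\ind_{F'}$, whose length is $\sqrt{|D|}$. Let $\omega$ be surface measure on the wall points, multiplied by the joint density of the weights and divided by $\sqrt{|D|}$.

Projecting along any coordinate $e\in D$ gives, for $f\ge0$,
\begin{equation}\label{eq:wall}
\int\ind\{e\in D\}f\,d\omega=\E\Bigl[\frac{e^{-\tau_e/n}}{n}\ind\{\tau_e>0\}\,f(\xi\text{ with $\xi_e$ replaced by }\tau_e)\Bigr].
\end{equation}
At the point on the right, $D=D_e$. Summing over $e$ and using \eqref{eq:tau},
\begin{equation}\label{eq:size}
\int|D|\,d\omega\le n/2,\qquad\int|D\setminus G_L|\,d\omega\le Cn/L^2.
\end{equation}

Fix $0<\zeta<L$. If an event $A$ is determined by $(G_\zeta,G_L)$ and has probability $o(1)$, then
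\begin{equation}\label{eq:typical}
\int|D\cap G_L|\ind_A\,d\omega=o(n).
\end{equation}
Indeed, by \eqref{eq:wall} an edge $e$ contributes at most
\[
n^{-1}\bigl[\Prob(A\mid\xi_e\le\zeta)+\Prob(A\mid\zeta<\xi_e\le L)\bigr]\le C\Prob(A,\ \xi_e\le L),
\]
and $\E[|G_L|;A]=o(n)$.

Let $\br(D)$ be the sum of the degrees in $D$ that are at least $3$.

\begin{lemma}\label{lem:branch}
We have $\displaystyle\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\int\br(D)\ind\{|D|\le\delta n\}\,d\omega=0$.
\end{lemma}
\begin{proof}
Fix $L$ and $\kappa>0$. For small $\delta$, with probability $1-o(1)$, every set of $j\le\delta n$ vertices spans at most $(1+\kappa)j$ edges of $G_L$. This is because the union bound is at most $\sum_{1\le j\le\delta n}(C(j/n)^\kappa)^j$.

Since all sets are locked, $D$ has no vertex of degree one. So its vertex set satisfies $|V(D)|\le|D|$. On the event above, if $|D|\le\delta n$, then
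\[
\br(D)\le3\sum_{v\in V(D)}(\deg_D(v)-2)=6(|D|-|V(D)|)\le6\kappa|D|+6|D\setminus G_L|.
\]
Off that event, use $\br(D)\le2|D|$ and \eqref{eq:typical}. By \eqref{eq:size}, the upper limit is at most $3\kappa+C/L^2$.
\end{proof}

\subsection{Pushing a vertex across the gap}
Fix distinct $v,v'\in V^*$. We use two vertices because parity may prevent one from changing alone. We define two ways to shift weights.
\begin{description}
\item[Down shift.] Put $W=\{v,v'\}$, and shift all edges leaving $W$.
\item[Up shift.] At each of $v$ and $v'$, call the $\beta$ cheapest edges to $V^\circ\setminus\{v,v'\}$ \emph{spokes}. Let $U$ be the set of their other ends, and put $W=U\cup\{v,v'\}$. Shift the edges from $U$ to the complement of $W$.
\end{description}
Let $\xi^{(t)}$ be obtained by adding $t$ to each shifted weight. Let $F_t$ be its optimum, and $\nu_t$ the number of shifted edges in $F_t$. Then $\nu_t$ is nonincreasing, and it drops whenever $F_t$ changes. The set $W$ is determined by unshifted weights. Hence the law of $\xi^{(t)}$ has density at most $e^{2\beta t}$ with respect to that of $\xi$.

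\begin{lemma}\label{lem:push}
For either shift and every $\eps>0$ there is a finite set of times with the following property. For each large $n$, at one of these times $t$, the probability is at most $\eps$ that $v,v'$ are both high in $F_t$ (down shift) or both low in $F_t$ (up shift).
\end{lemma}
\begin{proof}
Call the event in the statement $A_t$, and fix $t$ for the moment.

\emph{Step 1: regularity.} There are $R,R'$ such that, for large $n$, the following hold with probability at least $1-\eps$.
\begin{enumerate}
\item[(i)] The spokes, and all edges of $F_t$ meeting $W$, lie in $G_R$.
\item[(ii)] The spokes have distinct ends in $U$, and they are the only edges of $G_R$ inside $W$. At most $R'$ edges of $G_R$ leave $W$, and their outer ends are distinct.
\item[(iii)] No edge of $F_t$ joins two of these outer ends.
\end{enumerate}
Indeed, by Lemma~\ref{lem:crude}, the vertices that meet an edge of $F_n^*$ heavier than $R$ have expected density at most $C/R$. Balls of radius two in $G_L$ have sizes with bounded second moments. So for fixed $L$, symmetry and the Cauchy--Schwarz inequality show that the balls around $v,v'$ miss these vertices with probability tending to one as $R\to\infty$. The bound on the density transfers this to $F_t$, and (i) follows. Property (ii) is local convergence. Edges between the outer ends are heavier than $\sqrt n$ with probability $1-o(1)$, so the argument for (i) also gives (iii).

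\emph{Step 2: a change at $W$.} Suppose that $A_t$ and (i)--(iii) hold. For the down shift, delete edges at $v$ until its degree is $\alpha$. For the up shift, delete all edges from $v$ to the outside of $W$, and add all missing spokes at $v$. At least one is missing. At the other end of each added spoke, delete one edge of $F_t$. Such an edge exists since $0\notin B^\circ$, and it is shifted by (i) and (ii).

The same operation is available at $v'$. Performing one or both of them deletes an even number of edges leaving $W$, at least one of which is shifted. All degrees in $W$ remain allowed.

\emph{Step 3: repair outside $W$.} Let $Y$ be the set of outer ends of the edges that still leave $W$. Consider the factor problem on $K_n-W$ with $B_y$ replaced by $B_y-1$ for $y\in Y$. Pair the outer ends of the deleted edges. By (iii), these pairs and the edges of $F_t-W$ form a factor for this problem. So its optimum is at most $\xi(F_t-W)$ once the pairs are given weight zero.

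We claim that zeroing the pairs lowers the optimum by a tight amount. Condition on all weights at $W$. Under (ii) there are boundedly many choices of $Y$ and of the pairing, so fix a feasible one. The weights outside $W$ are still independent exponentials.

Zero the pairs one at a time. Zeroing $e$ lowers the optimum by at most $\tau_e^+$, computed in the current problem. Lemma~\ref{lem:crude} covers this problem, so \eqref{eq:tau} holds for the sum over edges not yet zeroed. By symmetry, at least a constant times $n^2$ edges have thresholds with the law of $\tau_e$. Hence $\Prob(\tau_e>x)\le C/x^2$, which proves the claim.

Combine the true optimum outside $W$ with the edges at $W$ from Step 2. We obtain a constant $K$ such that on $A_t$, apart from an event of probability $2\eps$, some factor has fewer than $\nu_t$ shifted edges and $\xi$-cost at most $\xi(F_t)+K$. At time $t'=t+K+1$ this factor beats $F_t$. Therefore
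\[
\Prob(A_t)\le2\eps+\Prob(\nu_{t'}<\nu_t).
\]

\emph{Step 4: choice of time.} Put $t_0=0$ and $t_{j+1}=t_j'$. By Step 1 there is $m$ with $\Prob(\nu_0>m)\le\eps$. If $\nu_0\le m$, then $\nu_t$ drops at most $m$ times. So $\Prob(A_{t_j})\le4\eps$ for some $j\le m/\eps$. Replace $\eps$ by $\eps/4$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:rsb}}
Let $\rho$ be the fraction of $V^*$ that is high in $F_n^*$. We first show that for every $\eps>0$ there is $c>0$ with
\begin{equation}\label{eq:high}
\limsup_n\Prob(\rho<c)\le2\eps.
\end{equation}
Take the up shift at a time $t$ given by Lemma~\ref{lem:push}, and write $\Prob_t$ for the shifted law. Symmetry gives $\Prob(\rho<c,\ v\text{ high})\le c$. Hence $\Prob_t(\rho<c)\le\eps+2ce^{2\beta t}$.

The density of $\Prob_t$ is $e^{tm/n}\ind\{\text{all shifted edges are heavier than }t\}$, where $m$ is the number of shifted edges. It is bounded, has mean one, and can be approximated in $L^1$ by functions of bounded neighbourhoods of $v,v'$. So its average over $v,v'$ tends to one in $L^1$. Symmetric events therefore have the same probability under $\Prob_t$ and $\Prob$, up to $o(1)$. This proves \eqref{eq:high}.

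Next apply Lemma~\ref{lem:push} to the down shift, with $\eps_1=\eps c^2$ in place of $\eps$. Let $T$ be the largest of the times, and follow the path $\xi^{(s)}$, $0\le s\le T$. Three distinct $0$--$1$ vectors are affinely independent, so ties among three factors have codimension two. Thus, almost surely, the optimum changes only at wall points.

Call a crossing a \emph{jump} if $v$ or $v'$ has degree at least $3$ in $D$. Call it \emph{large} if $|D|>\delta n$. Let $\mathcal H$ be the event that $v,v'$ are both high in $F_n^*$. A vertex can pass from high to low only in a jump. So a jump occurs on $\mathcal H$, apart from an event of probability $\eps_1$.

For a set $\Gamma$ of wall points, the expected number of crossings in $\Gamma$ is at most
\begin{equation}\label{eq:cross}
Te^{2T}\int_\Gamma\bigl(\deg_D(v)+\deg_D(v')\bigr)\,d\omega.
\end{equation}
To see this, let $u$ be the indicator vector of the shifted edges, and write $\xi=\xi'-su$ with $\xi'$ on a wall. The Jacobian of this change of variables is $|u\cdot(\ind_F-\ind_{F'})|/\sqrt{|D|}$. The density at $\xi$ is at most $e^{2T}$ times that at $\xi'$. Integration over $s$ gives \eqref{eq:cross}.

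Average \eqref{eq:cross} over the pairs $v,v'$. If $|D|\le n$, then
\[
\sum_{v\ne v'}\bigl(\deg_D(v)+\deg_D(v')\bigr)\ind\{\deg_D(v)\ge3\}\le(n+2|D|)\br(D)\le3n\br(D).
\]
By Lemma~\ref{lem:branch}, we can choose $\delta$ so that a jump that is not large has probability at most $\eps_1$ for large $n$. Consequently
\begin{equation}\label{eq:jump}
\Prob(\mathcal H,\text{ no large jump})\le2\eps_1.
\end{equation}

\emph{Proof of (a).} Choose $m$ with $\Prob(\nu_0>m)\le\eps_1$. At a large jump both optimal factors have $\xi$-cost at most $M_n+T\nu_0$. One of them differs from $F_n^*$ in more than $\delta n/2$ edges. Let $Z$ be the event that no factor of cost at most $M_n+Tm$ is this far from $F_n^*$. Then $\Prob(Z\cap\mathcal H)\le3\eps c^2$ by \eqref{eq:jump}. Since $Z$ is symmetric, \eqref{eq:high} gives
\[
\Prob(Z\cap\mathcal H)=\E[\rho^2;Z]+o(1)\ge c^2\bigl(\Prob(Z)-2\eps\bigr)-o(1).
\]
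Thus $\Prob(Z)\le5\eps+o(1)$, which proves (a).

\emph{Proof of (b).} Take $\eps=1/10$. By \eqref{eq:high} and \eqref{eq:jump}, a large jump has probability at least $c^2/2$ for large $n$. Averaging \eqref{eq:cross} once more gives $c_1>0$ with
\[
\int|D|\ind\{|D|>\delta n\}\,d\omega\ge c_1n.
\]
With probability $1-o(1)$ we have $|G_\zeta|\le\zeta n$. By \eqref{eq:size} and \eqref{eq:typical}, the edges of $D\cap G_\zeta$ therefore contribute at most $\zeta n/(2\delta)+o(n)$ to this integral. For small $\zeta>0$, equation \eqref{eq:wall} now gives
\begin{equation}\label{eq:chaos}
\sum_e\Prob(\tau_e>\zeta,\ |D_e|>\delta n)\ge c_1n^2/2.
\end{equation}
Each event here is independent of $\{\xi_e\le\zeta\}$, which has probability $(1+o(1))\zeta/n$. When both occur, $e$ belongs to $F_n^*$ and its deletion changes the optimum by $D_e$. This proves (b), after reducing $\delta$.

\emph{Proof of (c).} Choose an edge $e$ uniformly. Obtain $\xi'$ from $\xi$ by resampling $\xi_e$ conditionally on being at most $\zeta$. The law of $\xi'$ has density $|G_\zeta|/\E|G_\zeta|$ with respect to that of $\xi$, and this density tends to one in $L^1$. Also $\Prob(e\in F_n^*)\to0$, since $\E|F_n^*|\le\E|G_1|+\E M_n=O(n)$.

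By \eqref{eq:chaos}, the optima for $\xi$ and $\xi'$ differ in more than $\delta n$ edges with probability at least $c_1-o(1)$. The two outputs of a local rule, run with the same marks, differ in a tight number of edges. So every local rule errs on more than $\delta n/3$ edges with probability at least $c_1/2-o(1)$.\qed

\end{document}
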